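# Absence of Dimerization in a Spin-½ Heisenberg Chain Weakly Coupled to Phonons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-½ Heisenberg chain coupled to quantum Einstein phonons does not dimerize at weak coupling, for any phonon frequency $\Omega>0$. There are absolute constants $c_0>0$ and $p$ such that, for $g^2J/\Omega\le c_0\min(1,\Omega/J)^p$, rings and open chains have the same translation-invariant ground-state correlations in the thermodynamic limit. The limit has no dimer order, an infinite spin-correlation length, and no gap. The critical spin-Peierls coupling is therefore strictly positive, and it vanishes no faster than a power of $\Omega$ in the adiabatic limit. The phonon space is not truncated.

## I. INTRODUCTION

The subject of this paper is the ground state of the spin-phonon chain

$$
\mathcal H=\frac J2\sum_l(\vec\sigma_l\cdot\vec\sigma_{l+1}-1)\bigl(1+g(b_l^\dagger+b_l)\bigr)+\Omega\sum_l b_l^\dagger b_l ,\tag{1}
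$$

with $J,\Omega>0$. In a dimerized state the displacement $\delta_l=g\langle b_l^\dagger+b_l\rangle$ alternates along the chain.

A classical lattice is expected to dimerize at every $g\neq0$ [1]. For quantum phonons, the simulations of Kühne and Löw [2] and of Sandvik and Campbell [3] indicated a gapless phase below a finite coupling $g_c(\Omega)$. The phase boundary was later estimated by flow equations and Monte Carlo methods [4] and by large-scale DMRG [5]. Related couplings were treated by DMRG [6] and bosonization [7]. As Ref. [2] points out, however, the absence of a dimerization pattern at finite size and temperature does not establish a gapless phase. To our knowledge, absence of dimerization has been proved only at the integrable point $g=0$. There it follows from the loop representation [8,9] and the continuity of the four-state Potts transition [10,11].

We prove that the gapless phase extends to nonzero coupling at every frequency. Below, "the limit" means $T\to0$ and $N\to\infty$, in either order or jointly. Rings have even length $N$, and both ends of an open chain recede from the sites considered.

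**Theorem.** *There are absolute constants $c_0>0$ and $p<\infty$ such that the following holds whenever*

$$
g^2J/\Omega\le c_0\min(1,\Omega/J)^p .\tag{2}
$$

*(i) All local spin expectations and all $\delta_l$ converge. The limit is the same for rings and open chains, and it is invariant under translation by one site.*

*(ii) On rings, $N^{-2}\bigl\langle\bigl(\sum_l(-1)^l\vec\sigma_l\cdot\vec\sigma_{l+1}\bigr)^2\bigr\rangle\to0$.*

*(iii) In the limit, $\sum_{r\ge1}r\,|\langle\vec\sigma_0\cdot\vec\sigma_r\rangle|=\infty$.*

*(iv) For every $e>0$, some local spin operator has spectral weight at excitation energies in $(0,e]$ in the limit.*

Thus $g_c\ge\sqrt{c_0}\,(\Omega/J)^{1/2}$ for $\Omega\ge J$, and $g_c\ge\sqrt{c_0}\,(\Omega/J)^{(p+1)/2}$ for $\Omega\le J$.

Our starting point is the $\mathbb T$-circuit argument of Glazman and Peled [12], which Glazman and Lammers [13] used for the six-vertex model. It compares a state with its own translate inside a circuit of an auxiliary percolation process. Phonons carry information across such a circuit. We show that the comparison has a margin, and we use the margin to offset the phonons by the enhancement method of Aizenman and Grimmett [14]. A reduction over length scales controls the arbitrarily long memory $1/\Omega$.

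Section II sets up the loop representation. Section III bounds the dimerization by a percolation probability, and Sec. IV shows that this probability vanishes. The theorem is deduced in Sec. V, and Sec. VI concludes.

## II. LOOP REPRESENTATION

We put $J=1$ and $\varepsilon=g^2/\Omega\le1$. The letters $c,C$ denote positive absolute constants that may change from line to line. We write $B(x,r)=x+[-r,r]^2$ and $\Lambda_n=B(0,n)$.

### A. Bridges and clusters

Assign to bond $l$ the column $\{l\}\times\mathbb R$ in space and imaginary time. A *bridge* at $(l,t)$ cuts column $l$ and joins $(l-1,t)$ to $(l+1,t)$. Columns, points and bridges are even or odd according to $l$.

The even columns, cut by even bridges and joined by odd ones, fall into $k_e$ even clusters. The odd columns likewise fall into $k_o$ odd clusters. The boundaries between clusters are the loops.

Bridges come from two kinds of *objects*:

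- *Singles* consist of one bridge and have intensity $dt$ on each column.
- *Pairs* consist of bridges at $(l,t)$ and $(l,t+\tau)$, $\tau>0$, and have intensity $g^2e^{-\Omega\tau}dt\,d\tau$.

The density of pairs is $\varepsilon$. The Appendix shows that an open chain is described by the Poisson process $\omega$ of these objects, weighted by

$$
2^{k_e(\omega)+k_o(\omega)} .\tag{3}
$$

One bridge changes this weight by a factor of at most 2. We refer to this as finite energy. If a planar region contains $n_e$ even and $n_o$ odd bridges, then for a fixed exterior Euler's formula gives

$$
k_e-k_o=n_e-n_o+\text{const}.\tag{4}
$$

Without pairs, the odd clusters therefore form the quantum random-cluster model with $q=4$, cut rate $1/2$ and joining rate $2$, which is critical. We use its strong box-crossing property (Ref. [11], Theorem 1.5 and Sec. 5). It states that a large rectangle of given aspect ratio is crossed in either direction with probability bounded away from 0 and 1. The bounds are uniform in the size and in boundary conditions imposed at a proportional distance.

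### B. Monotonicity

Write $\omega\preceq\omega'$ if $\omega'$ arises from $\omega$ by adding odd objects and deleting even ones. This increases even connectivity and decreases odd connectivity.

An odd bridge multiplies (3) by $2^{\chi_e-\chi_o}$. Here $\chi_e$ indicates that the two even points it joins were already connected, and $\chi_o$ that the two odd points it separates remain connected. Hence the *birth factor* of an object, meaning the ratio of the weights with and without it, increases with $\omega$ for odd objects and decreases for even ones.

Coupled birth-and-death processes now give Holley's criterion [15,16]: one measure is stochastically below another if, for all $\omega\preceq\omega'$, its odd birth factors are smaller and its even birth factors larger. The FKG inequality follows. It persists after conditioning on any fixed class of objects, and the conditional law increases with the condition.

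For a box $\Lambda$, define $\mu_\Lambda^+$ on the objects with a bridge in $\Lambda$. Clusters are counted in $\Lambda$ with all even boundary points identified. A bridge outside $\Lambda$ receives the factor 2 if odd and $1/2$ if even. This measure dominates the conditional law for every exterior.

The measures $\mu_\Lambda^+$ therefore decrease to a limit $\mu^+$. By the usual argument [16], it is invariant and mixing under even shifts and time translations. Exchanging the parities defines $\mu^-$. If $\Theta$ is the shift by one column, then

$$
\mu^-=\Theta\mu^+\preceq\mu^+ .\tag{5}
$$

Our aim is to show that these two measures have the same bridge distribution.

### C. Signs

Give the odd clusters independent fair signs $s=\pm$. The components of $\{s=-\}$ are formed using vertical segments and horizontal steps between odd points two columns apart. The components of $\{s=+\}$ are formed in the same way. Paths of opposite sign cannot cross.

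**Lemma 1.** *Under $\mu^+$, all odd clusters and all components of $\{s=-\}$ are finite.*

*Proof.* We use Zhang's argument in a form that needs no rotation symmetry; compare Ref. [17]. By ergodicity and finite energy there is at most one infinite cluster of each parity [18]. Suppose that there is an odd one.

Take a large box whose outer columns are odd. For an arc $\alpha$ of its boundary, let $f(\alpha)$ be the probability that no odd-cluster path runs from $\alpha$ to infinity outside the box. Then $f(\alpha\cup\alpha')\ge f(\alpha)f(\alpha')$ by FKG, and $f\ge c$ on unit arcs. For the whole boundary, $f$ tends to zero as the box grows.

Fix a small $a>0$ and successively cut off minimal unions of unit arcs with $f\le a$. Each has $f\ge ca$. For a large box we can make seven cuts and still have $f\le a$ on the remainder. All eight arcs are long if $a$ is small.

By (5), each arc shifted by one column emits an infinite even path outside the shifted box with probability at least $1-a$. With positive probability, arcs 1 and 5 thus emit odd paths while arcs 3 and 7 emit even paths. In the plane this contradicts uniqueness.

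The signed measure is now ergodic, and Ref. [18] gives at most one infinite component of each sign. Repeat the argument conditionally on $\omega$. The signs are independent, so FKG holds, and $f\ge1/2$ on an arc meeting only one cluster. The symmetry $s\to-s$ replaces (5). ∎

By Lemma 1 and (4), birth factors are determined by finite clusters and pass to the limit. Consequently the joint law $P$ of $(\omega,s)$ has, in every bounded region and given its exterior, a density proportional to

$$
2^{k_e(\omega)}\,\mathbf 1[s\text{ is constant on odd clusters}].\tag{6}
$$

We shall use two local modifications. A random modification has *cost* $K$ if the image of $P$ under it is at most $KP$.

A *cell* is a segment $\{l\}\times[5k,5k+5]$ with $l$ odd. To *paint* a set of cells, extend each maximal vertical run of them at both ends by uniform random lengths in $(0,1)$. Put singles at the new ends. Delete the odd singles between them and all even objects attached to the extended run. Then give the run the chosen sign.

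The inserted singles can be recognized in the result. Summing (6) over the deleted objects and old signs shows that the cost is at most a factor $C$ per cell and a factor 2 per pair bridge in the runs.

**Lemma 2.** *Let $r\ge C$, and suppose that $B(x,6r)$ contains no pair bridge. There is a modification inside this box, of cost $C$, that produces a minus circuit around $x$ in $B(x,5r)\setminus B(x,4r)$. It creates no pairs and changes signs only from $+$ to $-$.*

*Proof.* Condition on the exterior, including the boundary signs. By (4) and (6), $s$ is obtained from a ferromagnetic four-state Potts model by grouping its states into two classes. This fuzzy Potts measure satisfies the FKG lattice condition [19], which survives conditioning on boundary signs. Discretizing time, we see that $s$ is positively associated.

The law of $\omega$ is a monotone measure conditioned on the increasing event that boundary points of opposite sign are not connected. It therefore dominates the minimal measure without pairs. By box crossing, there is an even circuit in $B(x,6r)\setminus B(x,5r)$ with probability at least $c$.

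Inside the outermost such circuit we have the critical model with independent signs. With probability at least $c$ it has an odd circuit of sign $-$ in the required annulus.

Conditioning on a minus circuit thus multiplies the density by at most $C$. It also lowers $s$ stochastically. Couple the two sign laws monotonically and resample the bridges given the new signs. ∎

## III. DIMERIZATION AND PERCOLATION

### A. Exploration

Fix $n\gg m$, both multiples of 10. The *source* is the set of odd points outside the interior of $\Lambda_n$, and the *target* is $\Lambda_m$. For a set $R$ of odd points, $R+j$ is its translate by $j$ columns. We write $R\pm1=(R-1)\cup(R+1)$ and $R^+=R\cup(R-2)\cup(R+2)$.

Put $I_k=(5k+2,5k+3)$ and $K_k=[5k+1,5k+4]$. A right or left *window* is a triple $(l,\pm,k)$ with $l$ odd. It has three associated sets:

$$
\text{wall }\{l\}\times K_k,\qquad 
\text{pane }\{l\pm2\}\times I_k,\qquad 
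\text{frame }\{l,l\pm2,l\pm4\}\times K_k .
$$

Each window is *marked* independently with a small probability $\eta$.

We grow a closed set $R$, starting from the source. A window is *exposed* if $R$ meets its frame in exactly the wall, there is no bridge on $\{l\pm1\}\times I_k$, and no part of its pane has been inspected. Repeat the following steps until nothing changes.

1. Reveal all objects with a bridge in $R\cup(R\pm1)$ and all odd pairs with a bridge in $R^+$. Add both bridge points of these odd pairs to $R$.
2. Inspect $s$ on $R^+$ and just beyond the endpoints of $R$, omitting the panes of exposed windows. Whenever a minus sign is found, add the closure of its maximal vertical minus interval to $R$.
3. For each exposed window, ask only whether the statement "it is marked, or $s\equiv+$ on its pane" is true. If not, inspect the pane as in step 2.

The procedure terminates because $\Lambda_n$ contains finitely many bridges.

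We bound $R$ by a percolation process. An odd point is *occupied* if it lies in the source, lies in the closure of $\{s=-\}$, or is a bridge of an odd pair. A *path* may follow occupied vertical segments, step horizontally between occupied points two columns apart, and jump between the bridges of an odd pair.

There is one exception. A window is a *gate* if:

- its frame avoids the source, the target and all bridges of odd pairs;
- its wall has sign $-$, and there is no bridge on $\{l\pm1\}\times I_k$;
- on each of the other two columns of its frame the minus set is one interval with closure in $I_k$, and these two intervals overlap.

At a marked gate, steps from the wall to the pane are forbidden. Let $\mathcal E$ be the event that a path leads from the source to the target.

Every point of $R$ is reached by a path. Indeed, the wall of a marked gate enters $R$ all at once. Its pane is inspected only if $R$ already contains one of the two short intervals, and these intervals are connected to each other.

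### B. Comparison with the shifted state

**Proposition 1.** *There is an absolute $\eta_0>0$ such that, for $\eta\le\eta_0$, $m\ge100$, and every bounded increasing function $F$ of the bridges in $\Lambda_{m/2}$,*

$$
\mu^+(F)-\mu^-(F)\le2\|F\|_\infty P(\mathcal E).\tag{7}
$$

*Proof.* For a set $A$ of even points and a set $B$ of odd points, define $\nu[A,B]$ by (3), counting only clusters that miss $A\cup B$ and forbidding pairs with a bridge in $A\cup B$. We call these points *pinned*. The measure is monotone. By Holley's criterion it increases with $A$ and decreases with $B$.

Condition on the completed exploration, and suppose that $R$ misses the target. The remaining objects have the weight (6), subject to the answers received. These require $s=+$ on $R^+\setminus R$ and just beyond the endpoints of $R$. On the pane of an exposed window, the requirement is replaced by the factor

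$$
\eta+(1-\eta)\,\mathbf 1[s\equiv+\text{ on the pane}].
$$

Accordingly, let $\nu_R$ be $\nu[R\pm1,R^+]$ with two changes at each exposed window. Singles on $\{l\pm1\}\times I_k$ are forbidden, and the pane is pinned only when a switch of prior probability $1-\eta$ is on. Pairs stay forbidden on the pane. A switch that is on acts in the order like an even object, so $\nu_R$ is monotone. The allowed singles on $R$ and $R\pm1$ do not affect its weight.

After summing over signs, the conditional law differs from $\nu_R$ in two ways. The points of $R\pm1$ need not be connected to each other, and revealed even pairs may leave fixed even bridges in the unexplored region. Both differences lower the measure. Since $F\circ\Theta$ is decreasing, we obtain

$$
E[F\mid\text{exploration}]\le\nu_R(F),\qquad 
\nu_R(F\circ\Theta)\le E[F\circ\Theta\mid\text{exploration}].\tag{8}
$$

It remains to show that $\nu_R(F)\le\nu_R(F\circ\Theta)$. Put $\nu_*=\nu[A_*,B_*]$, where

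$$
A_*=(R\pm1)\cup\bigcup_{\rm right}\{l+3\}\times\partial I_k,\qquad 
B_*=R\cup(R+2)\cup\bigcup_{\rm left}\{l-2\}\times\partial I_k ,
$$

and the unions run over exposed windows. We claim that

$$
\nu_R(F)\le\nu_*(F).\tag{9}
$$

We change one window at a time without lowering the expectation of $F$. Let $\pi^1$ and $\pi^0$ be the current measure with that window's switch on and off. The current measure equals $(1-\eta')\pi^1+\eta'\pi^0$ with $\eta'\le C\eta$. This bound holds because the ends of the pane are pinned, so the switch has no effect when the pane carries no single.

*Left windows.* Unpin the pane and allow singles on $\{l-1\}\times I_k$. Each such single merely pins a point of the pane. Given these singles, the law is therefore at least $\pi^1$. It equals $\pi^0\succeq\pi^1$ if there are none, which has probability at least $c$. The expectation of $F$ does not decrease if $C\eta\le c$.

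*Right windows.* Let $y_1,y_2$ be the lower and upper ends of $\{l+3\}\times I_k$. First pin $y_1$, which raises the measure, and define $\pi^0,\pi^1$ with this pin present.

Let $\xi$ be the set of objects with a bridge on $\{l+3\}\times I_k$, and let $U=\{\xi=\emptyset\}$. This increasing event has probability at least $c$. On $U$ no even bridge is attached to the pane, and both neighboring even segments are connected to pinned points. The singles on the pane then decouple from everything else. Hence

$$
\pi^0(F)\le\pi^0(F\mid U)=\pi^1(F\mid U).
$$

Forcing the switch on therefore lowers the expectation of $F$ by at most $C\eta\,\mathrm{Cov}(F,\mathbf 1_U)$. Here and below, covariances refer to $\pi^1$.

Now pin $y_2$. This multiplies the weight by $(1+G)/2$, where $G$ indicates that $y_2$ was already connected to a pinned point. The expectation of $F$ rises by at least $\frac12\mathrm{Cov}(F,G)$.

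The function $\gamma(\xi)=\pi^1(G\mid\xi)$ is increasing in the order $\preceq$, and $\gamma(\emptyset)=1$. For $\xi\ne\emptyset$ we have $\gamma(\xi)\le1-c$. Indeed, $y_2$ is cut off if there is a single on $\{l+3\}\times(5k+3,5k+4)$ and no bridge on $\{l+2,l+4\}\times K_k$. Thus $\gamma-c\mathbf 1_U$ is still increasing, and two applications of FKG give

$$
\mathrm{Cov}(F,G)\ge\mathrm{Cov}(F,\gamma)\ge c\,\mathrm{Cov}(F,\mathbf 1_U).
$$

For small $\eta$ the gain is at least the loss. After treating all windows, unpin the odd points outside $B_*$. This raises the measure once more and proves (9).

Apply (9) to the mirror image $-R$ and then reflect by $l\mapsto1-l$. This reflection reverses the order, takes $\nu_{-R}$ to $\Theta\nu_R$, and takes the measure $\nu_*$ of $-R$ to that of $R$. We obtain $\nu_*(F)\le\nu_R(F\circ\Theta)$.

Averaging (8) and using (5) proves (7), since $R$ can meet the target only on $\mathcal E$. ∎

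## IV. PERCOLATION ESTIMATE

**Proposition 2.** *Under (2) one can choose $\eta\le\eta_0$ so that $P(\mathcal E)\to0$ as $n\to\infty$, for every large $m$.*

### A. Interpolation

Pairs help paths to spread and marks hinder them. We switch both on with a parameter $u\in[0,1]$. Each odd pair is *active* independently with probability $u$, and only active pairs supply occupied points and jumps. Each window is marked with probability $u\eta$. The law of $(\omega,s)$ and the definition of a gate are unchanged.

At $u=0$, Lemma 1 gives $P(\mathcal E)\to0$. Russo's formula reads

$$
\frac{d}{du}P(\mathcal E)=S-\eta D,\tag{10}
$$

where $S$ and $D$ are the expected numbers of pairs and windows whose activity or mark is pivotal for $\mathcal E$.

Let In be the set of points reached from the source, and Out the set from which the target is reached. There is a *contact* in a region if $\mathcal E$ fails and both In and Out meet that region.

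Fix a large absolute integer $r_0$, and let $x$ run over $2\mathbb Z\times\mathbb Z$. A contact in $B(x,r_0)$ is *clean* if $B(x,100r_0)$ meets no pair bridge and no frame of a marked window. Define

$$
\Pi=\sum_xP(\text{clean contact in }B(x,r_0)),\qquad 
\widehat\Pi=\sum_xP(\text{contact in }B(x,100r_0)).
$$

Both sums are finite.

Painting cells with $+$ cannot create $\mathcal E$. To see this, note that each column of a frame is either left unchanged or made entirely positive. If a gate is destroyed while its wall and pane survive, its third column has become positive. The minus interval on the pane is then a dead end. Deleting pairs or even singles without changing signs cannot create $\mathcal E$ either.

### B. Long pairs

**Lemma 3.** *Let $\ell=\lceil C_1\max(1,1/\Omega)\rceil$, with $C_1$ a sufficiently large absolute constant. If $\eta=\ell^{-2}$, $\varepsilon\ell^2\le c$ and $m\ge10\ell$, then*

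$$
\widehat\Pi\le\ell^C(\Pi+D),\qquad S\le\varepsilon\ell^C(\Pi+D).\tag{11}
$$

*Proof.* Tile the plane by square blocks of side $\ell$. The *span* of a pair is the set of blocks met by the segment between its bridges. A pair of length $\tau$ spans at most $2+\tau/\ell$ blocks.

For $\widehat\Pi$, start from the at most four blocks meeting $B(x,100r_0)$. For $S$, start from the span of the pivotal pair, and declare that pair inactive. Repeatedly add the span of every pair, of either parity, with a bridge within distance $10\ell$ of the current set.

Call the resulting set of blocks $Y$ and the set of pairs involved $\mathcal A$. The $6\ell$-neighborhood of $Y$ is connected. Hence there are at most $C^j$ possible sets of size $j$ near a given point. We modify the configuration in three steps.

*Step 1: removal of pairs.* Paint with $+$ the cells containing bridges of odd pairs in $\mathcal A$, and then delete $\mathcal A$. No pair bridge remains within $10\ell$ of $Y$, and $\mathcal E$ still fails. All changes occur within a bounded distance of $Y$, so there is a contact in its $\ell$-neighborhood.

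The spans in $\mathcal A$ cover at least $|Y|-4$ blocks. Integrating over $\mathcal A$ in (6), we find that for fixed $Y$ and any $M>0$ the cost is at most

$$
e^{-M(|Y|-4)}\sum_{j\ge0}\frac{V^j}{j!},\qquad 
V=C\ell^2|Y|\int_0^\infty g^2e^{-\Omega\tau}e^{M(2+\tau/\ell)}d\tau .\tag{12}
$$

If $\ell\Omega\ge2M$, then $V\le Ce^{2M}\varepsilon\ell^2|Y|$. For small $\varepsilon\ell^2$ we have $V\le|Y|$, and the cost is at most $e^{4M}e^{-(M-1)|Y|}$. For large $M$, the same count applied to intermediate stages of the construction shows that $Y$ is almost surely finite.

For $S$, one pair of $\mathcal A$ is distinguished. The sum in (12) becomes $\sum_j jV^j/j!$, which gives an extra factor $V$.

*Step 2: removal of marks.* Remove one at a time the marks whose frames come within $10\ell$ of $Y$. The cost is at most $(1-\eta)^{-C\ell^2|Y|}\le C^{|Y|}$. If $\mathcal E$ appears, the last mark was pivotal, and we stop.

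*Step 3: shrinking the contact.* Put $r=\lfloor\ell/100\rfloor$. Cover the $6\ell$-neighborhood of $Y$ by a connected grid of spacing $2r$, and apply Lemma 2 at its points in turn. The total cost is at most $C^{|Y|}$.

Circuits at neighboring grid points intersect, because their interiors overlap and neither can contain the other. One circuit surrounds a point of In and one surrounds a point of Out. No path can jump into or out of these circuits, and neither source nor target fits inside one. Their union therefore joins In to Out.

Stop just before the modification that first produces $\mathcal E$. At that moment there is a contact in $B(x,7r)$, where $x$ is the grid point about to be treated.

The same argument turns a contact in a box of radius $\rho>r_0$ into a contact in a box of radius $\rho/2$, centered within distance $2\rho$. One uses circuits of scale $\lfloor\rho/20\rfloor$. Only a bounded number of them is needed, so this step has cost $C$.

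After $O(\log\ell)$ repetitions, at total cost $\ell^C$, we reach radius $r_0$. The center has moved by less than $\ell$, so the final contact is clean.

The constants in Steps 2 and 3 do not depend on $M$. Choose $M$ large enough for (12) to outweigh all factors $C^{|Y|}$, and then choose $C_1\ge2M$ large. Summing over $Y$ and over the locations involved gives (11). ∎

### C. Construction of a gate

**Lemma 4.** *For $0<\theta<1$,*

$$
\Pi\le C\theta^{-C}D+C\theta\,\widehat\Pi+C_mP(\mathcal E),\tag{13}
$$

*where $C_m$ does not depend on $n$ or $u$.*

*Proof.* Consider a clean contact at $x$. There are three cases.

*Near the source or target.* If $B(x,50r_0)$ meets either, paint with $-$ all cells meeting this box. This has bounded cost and produces $\mathcal E$. Every path realizing $\mathcal E$ then meets the painted set.

Only $C_m$ points $x$ are near the target. Near the source, the painted set is connected and touches the source. Two disjoint sets of this kind cannot both be unavoidable, since a path could start from whichever it visits last. Each resulting configuration thus arises from boundedly many such $x$. This gives the last term of (13).

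*Nearly simultaneous sign changes.* For the remaining $x$, put $Q=B(x,10r_0)$. Consider the two odd columns immediately to the left and right of $Q$. List the times of their sign changes in the time range of $Q$, together with the top and bottom times of $Q$.

If two of these times are within $\theta$, paint both columns with $+$ over that range. A contact in $B(x,100r_0)$ remains. The cost is $C\theta$, because one of the deleted singles was confined to a set of times of length $O(\theta)$. This gives the middle term.

*Separated sign changes.* Otherwise, condition on the exterior of $Q$. A *terminal* is either a maximal minus interval of a flanking column within the time range of $Q$, or a minus point on the top or bottom of $Q$.

No path from source to target avoids $Q$. Using paths that avoid $Q$, some terminal is reached from the source and another leads to the target. We extend these two terminals into $Q$ by minus arms that do not touch each other.

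Shift time so that $Q$ has range $[-h,h]$. Number its odd columns consecutively by $j$, with the middle between $j=1$ and $j=2$. Assign a level to each of the two terminals:

- For a side terminal, take a time in it at distance at least $\theta/3$ from its ends.
- For a top or bottom terminal, take a time at depth $\theta/8$, reached by a vertical segment. If both terminals are on the same end of $Q$, the one farther from the middle instead gets depth $\theta/4$, with ties broken arbitrarily.

At its level, each arm runs horizontally with thickness $\theta/100$ to one of the columns $j=0,3$. It then continues vertically. Up to time reflection there are two possibilities.

If both levels exceed $-h/2$, the lower arm takes the nearer of the two columns and the upper arm takes the other. Both run down to time $-h+1$. The upper horizontal piece passes above the lower arm's long vertical piece, if it reaches that column at all. The lower horizontal piece stays at least two odd columns from the upper arm's long vertical piece. If both terminals are on top, they are not in adjacent odd columns, and the choice of depths keeps their initial segments clear of the other arm.

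If one level is at least $h/2$ and the other at most $-h/2$, the arms take different columns and run past each other over $[-h/4,h/4]$.

In either case the arms are nowhere adjacent, and they run side by side over some interval $K_k$. Insert overlapping minus intervals inside $I_k$ on columns $j=1,2$. End all other top and bottom terminals within depth $\theta/20$. Make the rest of $Q$ positive, and put no even bridge in $Q$.

Apart from the connection just inserted, this joins only terminals that were already connected without entering $Q$. The inserted connection is a gate whose wall lies on the arm from the source. Its mark is therefore pivotal.

The pattern requires a bounded number of singles, each with a tolerance of at least $c\theta$. By (6) its conditional probability is at least $c\theta^C$. Each window belongs to boundedly many boxes $Q$, which gives the first term of (13). ∎

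### D. Proof of Proposition 2

Insert the first bound of (11) into (13). Taking $\theta$ to be a sufficiently high negative power of $\ell$ yields

$$
\Pi\le\ell^CD+2C_mP(\mathcal E).
$$

With $\eta=\ell^{-2}\le\eta_0$, Eqs. (10) and (11) now give

$$
\frac d{du}P(\mathcal E)\le(\varepsilon\ell^{C_2}-\ell^{-2})D+C_{m,\ell}P(\mathcal E),
$$

where $C_2$ is absolute and $C_{m,\ell}$ is independent of $n$ and $u$.

Take $p=C_2+2$ and $c_0$ small. Then (2) implies the smallness condition of Lemma 3 and makes the first term nonpositive. Hence

$$
P_{u=1}(\mathcal E)\le e^{C_{m,\ell}}P_{u=0}(\mathcal E)\longrightarrow0\qquad(n\to\infty).\qquad∎
$$

## V. GROUND-STATE PROPERTIES

### A. Dimerization

By Propositions 1 and 2 and Eq. (5), $\mu^+$ and $\mu^-$ have the same bridge distribution $\mu$. It is mixing and invariant under $\Theta$. By Lemma 1, all its clusters and loops are finite.

For an open chain, the conditional law in a fixed box $\Lambda$ lies between $\mu_\Lambda^-$ and $\mu_\Lambda^+$. The only exception comes from pairs longer than $1/(2T)$, whose probability vanishes. The bridge distribution therefore converges locally to $\mu$.

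For a ring, this argument applies to the weight (3), which differs from the true weight by a factor of at most 2. Every limit point is thus absolutely continuous with respect to $\mu$. It is also shift invariant, so it equals $\mu$ by ergodicity.

A local spin expectation is the average of a bounded function of the loop connections among the sites involved [8]. Since the loops are finite, these expectations converge to a translation-invariant, clustering state. For the phonons, $\langle[\mathcal H,b_l]\rangle=0$ gives the elementary identity

$$
\delta_l=\frac{g^2J}{\Omega}\bigl(1-\langle\vec\sigma_l\cdot\vec\sigma_{l+1}\rangle\bigr),\tag{14}
$$

where we have restored $J$. This is the exact form of the $g^2/\Omega$ law observed in Ref. [2], and it completes the proof of (i).

By translation invariance and the Cauchy–Schwarz inequality, the quantity in (ii) is at most the corresponding quantity for a block of fixed even length $L$. In the limit, clustering makes the latter tend to zero as $L\to\infty$. This proves (ii).

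### B. Correlations

We follow Ref. [8]. The correlation $\langle\vec\sigma_i\cdot\vec\sigma_j\rangle$ is $3(-1)^{i-j}$ times the probability that sites $i$ and $j$ lie on the same loop at time zero.

Since all clusters are finite, infinitely many loops surround the origin. Each crosses the time-zero line on both sides. The sum of these probabilities over $i\le0<j$ therefore diverges, which is (iii).

### C. Excitations

We use the twist operator [20]

$$
W=\exp\Bigl(\frac{i\pi}2\sum_{|l|\le L}(1+l/L)\,\sigma_l^z\Bigr).
$$

Reflection about site 0, combined with a spin flip, sends $W$ to $-W$. Hence $\langle W\rangle=0$ on rings. A spin flip alone exchanges $W$ and $W^\dagger$, so

$$
\langle W^\dagger\mathcal HW-\mathcal H\rangle=\frac J2\Bigl(\cos\frac\pi L-1\Bigr)\sum_{l=-L}^{L-1}\Bigl\langle(\sigma_l^x\sigma_{l+1}^x+\sigma_l^y\sigma_{l+1}^y)\bigl(1+g(b_l^\dagger+b_l)\bigr)\Bigr\rangle .
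$$

By rotation invariance, each summand is a linear combination of $1+\delta_l$ and the density of bridges. Both are bounded. The ground-state spectral measure of $W$ is thus a probability measure on $[0,\infty)$ with mean at most $CJ/L$, also in the limit.

Its Laplace transform is the imaginary-time correlation of $W$. Mixing and finiteness of the loops make this correlation tend to $|\langle W\rangle|^2=0$ at large times. The spectral measure therefore has no atom at zero, and at least half of its weight lies in $(0,2CJ/L]$. This proves (iv).

## VI. CONCLUSIONS

Quantum phonons of any positive frequency leave the Heisenberg chain gapless and undimerized over a nonzero range of couplings. This establishes the weak-coupling phase inferred numerically in Refs. [2–5] and bounds its width from below by a power of the frequency.

We have not evaluated $c_0$ or $p$, and we do not expect the bound to be sharp. For fast phonons, for example, Ref. [4] finds $g_c$ proportional to $\Omega/J$. The theorem does not address the dimerized side or the nature of the transition.

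## APPENDIX

Let $E_l=(1-\vec\sigma_l\cdot\vec\sigma_{l+1})/2$, $x_l=b_l^\dagger+b_l$ and $\beta=1/T$. Expansion about the free phonons, with partition function $Z_0$, gives

$$
\frac Z{Z_0}=\sum_{j\ge0}\ \sum_{l_1,\dots,l_j}\int_{0<t_1<\dots<t_j<\beta}d^jt\;
\mathrm{Tr}(E_{l_j}\cdots E_{l_1})\,\Bigl\langle\mathcal T\prod_{i=1}^j\bigl(1+gx_{l_i}(t_i)\bigr)\Bigr\rangle_0 .
$$

The trace is 2 raised to the number of loops [8]. By Wick's theorem, the phonon average is a sum over partial pairings of bridges on the same column. Each pair carries the factor

$$
g^2\langle\mathcal T x_l(t)x_l(t')\rangle_0=g^2\sum_{k\in\mathbb Z}e^{-\Omega|t-t'+k\beta|}.
$$

This is the pair intensity of Sec. II, wrapped around the time circle. Such retarded vertices are also used in Monte Carlo work [21]. All terms are nonnegative, and the series converges because there are at most $N+j$ loops.

For an open chain, with the two outer regions counted as columns without bridges, the number of loops is $k_e+k_o-1$. For a ring it is $k_e+k_o-1$ or $k_e+k_o$. This gives (3), up to a factor of at most 2 for rings.
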